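\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,stmaryrd,mathtools}

\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}
\newtheorem{remark}[equation]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\af}{\mathfrak a}
\newcommand{\bmf}{\mathfrak b}
\newcommand{\gf}{\mathfrak g}
\newcommand{\hf}{\mathfrak h}
\newcommand{\kf}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\nf}{\mathfrak n}
\newcommand{\pf}{\mathfrak p}
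\newcommand{\tf}{\mathfrak t}
\newcommand{\uf}{\mathfrak u}
\newcommand{\zf}{\mathfrak z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\tN}{\widetilde{\mathcal N}}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\met}{\mathsf g}
\newcommand{\symp}{{\sslash}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\begin{document}

\title{Hyperk\"ahler implosion for all compact groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C26, 53D20, 14L24}

\begin{abstract}
  For every simply connected compact Lie group, we make the affine
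  closure of the cotangent bundle of the basic affine space into a
  stratified hyperk\"ahler cone. Its torus reductions carry the metrics
  of Kronheimer, Biquard and Kovalev. The hyperk\"ahler potential is
  continuous and is given by an explicit formula.
\end{abstract}

\maketitle

\section*{Introduction}

Symplectic implosion \cite{GJS} trades a Hamiltonian action of a compact
group $K$ for an action of a maximal torus $T$ on a singular space. It is
governed by one universal example, the affine closure of $G/N$, where
$G=K_\C$ and $N$ is a maximal unipotent subgroup. Dancer, Kirwan and
Swann \cite{DKS} proposed that the universal example in hyperk\"ahler
geometry should be
\[
  Q=(G\times\bmf)\symp N=\Spec\cO\bigl(T^*(G/N)\bigr).
\]
For $K=\SU(n)$ they used quivers to prove that $Q$ is an affine variety
and a stratified hyperk\"ahler space, with the Kostant varieties as torus
reductions.

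The algebraic part of their theorem is now known for all $K$. Ginzburg
and Riche \cite{GR} proved finite generation, the Weyl group $W$ acts on
$Q$ \cite{GR,GK}, and $Q$ has symplectic singularities, by Jia \cite{Jia}
in type $A$ and Gannon \cite{Gannon} in general. Bellamy and Gannon
\cite{BG} have described its GIT quotients by the torus.

Less is known about the metric. A twistor approach was proposed in
\cite[\S8]{DKS-twistor}. Dancer, Kirwan and R\"oser \cite{DKR} built
candidates for the implosion from Nahm's equations, but with a metric
which need not be positive definite. Very recently Odaka \cite{Odaka},
following \cite{NO,XZ}, has shown that every symplectic singularity is
the germ of a cone whose smooth locus is hyperk\"ahler. This applies at
the vertex of $Q$. It is an existence theorem on the smooth locus, and
does not describe the singular strata or identify the reduced metrics.
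Continuity of the potential across the singular set is recorded there as
an expectation \cite[\S2.1]{Odaka}.

In this paper we construct the stratified hyperk\"ahler structure on the
whole of $Q$ for every simply connected $K$; other compact connected
groups reduce to this case. The main result is Theorem~\ref{thm:main}.
The strata are indexed by the pairs consisting of a Levi subgroup
$L\supset T_\C$ and a nilpotent orbit of $L$ which is regular in no
simple factor. Each has a positive definite hyperk\"ahler metric. The
group $K\times(T\rtimes W)$ preserves the structure, and both the moment
maps and an action of $\SU(2)$ rotating the complex structures are
continuous on $Q$. At every level the torus reduction is made up,
isometrically, of the manifolds of Kronheimer \cite{Kr-ss,Kr-nil},
Biquard \cite{Biquard} and Kovalev \cite{Kovalev}. We then show in
Theorem~\ref{thm:potential} that one continuous function,
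\[
  \rho=\frac23\int_0^\infty\bigl(\abs{A(t)}^2-\abs\tau^2\bigr)\,dt
  +\sum_{\alpha>0}\abs{\ip{\alpha^\vee,\tau}},
\]
is a hyperk\"ahler potential on all the strata. Here $\tau$ is the moment
map for $T$, and $A(t)$ is the solution of Nahm's equations starting at
the moment map for $K$. As a consequence the metrics fit together
smoothly along each symplectic leaf. We do not use \cite{Odaka}.

Our method is to lift the twistor lines of the known metrics on adjoint
orbits to $Q$. The resulting structure is controlled by a symmetric
matrix $V$, which plays the part of the Gibbons--Hawking potential, and
the main difficulty is to prove that $V$ is positive. We show that $V$ is
superharmonic on each torus reduction and that, on a generic reduction,
it is bounded below and tends to zero on a definite proportion of large
balls. Positivity then comes from the maximum principle.

The paper is arranged as follows. In \S\ref{sec:implosion} we review the
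variety $Q$ and fix its symmetries, and in \S\ref{sec:strata} we stratify
it. Section~\ref{sec:nahm} collects what we need about Nahm's equations.
The twistor lines are constructed in \S\ref{sec:lines} and positivity is
proved in \S\ref{sec:positivity}. We deduce the main theorem in
\S\ref{sec:main}. In \S\ref{sec:potential} we compute the potential and
look at some examples.

\section{The complex-symplectic implosion}
\label{sec:implosion}

Let $K$ be compact, connected and simply connected, and let $B=T_\C N$ be
a Borel subgroup of $G$. Put $\hf=\tf_\C$ and $\af=i\tf$. We fix an
invariant symmetric bilinear form $\ip{\cdot,\cdot}$ on $\gf$ which is
positive definite on $i\kf$, and use it to regard roots and weights as
elements of $\af$. Let $c$ be the conjugation of $G$ and $\gf$ fixing $K$
and $\kf$, and put $x^*=-c(x)$. Centralisers in $G$ are written
$Z(\cdot)$.

The group $G\times T_\C$ acts on $T^*(G/N)=G\times_N\bmf$, the torus by
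$t[g,b]=[gt,\Ad(t^{-1})b]$. We write $\sX_b$ and $\sY_\eta$ for the real
vector fields generated by $b\in\gf$ and $\eta\in\hf$ under the two
actions. Put $\mu[g,b]=\Ad(g)b$, let $\nu[g,b]$ be the $\hf$-component of
$b$, and let $\Omega=-i\,d\ip{b,g^{-1}dg}$. Then
\begin{equation}
  \label{eq:moment}
  \Omega(\sX_b,\cdot)=d\ip{\mu,ib},\qquad
  \Omega(\sY_\eta,\cdot)=d\ip{\nu,i\eta}.
\end{equation}

The algebra $R=\cO(G\times_N\bmf)$ is finitely generated
\cite[\S3.6]{GR}. So $Q=\Spec R$ is a normal affine Poisson variety, in
which $G\times_N\bmf$ is open with complement of codimension at least
two. We write $R_\lambda$ for the space of $f\in R$ with
$f(tq)=\lambda(t)f(q)$ for $t\in T_\C$. The map $(\mu,\nu)$ identifies
$Q\symp T_\C$ with the normal variety
\[
  X=\gf\times_{\hf/W}\hf ,
\]
whose fibres over $\hf$ are the Kostant varieties. The Gelfand--Graev
action of $W$ on $Q$ is Poisson, commutes with $G$, combines with $T_\C$
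to give an action of $T_\C\rtimes W$, and covers the action on the second
factor of $X$ \cite[\S1.3]{GK}.

The Grothendieck map $G\times_B\bmf\to X$ is proper, and is an
isomorphism over the set $X^\circ$ of pairs $(x,y)$ with $x$ regular,
whose complement has codimension at least two \cite[\S3.1]{CG}. Since the
complement of an affine open set has pure codimension one, the preimage
$Q^\circ$ of $X^\circ$ lies in $G\times_N\bmf$. It is a principal
$T_\C$-bundle over $X^\circ$. All units on $X^\circ$ are constant, so we
have the following \emph{rigidity}: an automorphism of $Q$ which commutes
with $T_\C$, covers the identity of $X$ and fixes a point of $Q^\circ$ is
trivial.

Choose a principal triple $(e,h,e^*)$ with $e\in\nf$ and
$h=\sum_{\alpha>0}\alpha^\vee$. Let $\iota\colon\SL(2,\C)\to G$ be the
associated homomorphism and put $q_0=[1,e]\in Q^\circ$. We compose each
$w\in W$ with an element of $T_\C$ so that it fixes $q_0$; by rigidity
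this is still an action of $W$. We grade $R$ by the $\C^*$-action
\[
  s\cdot[g,b]=[gs^h,s^2\Ad(s^{-h})b],
\]
for which $\mu$, $\nu$ and $\Omega$ have degree two. For
$z=(z_0,z_1)\in\C^2$ put $jz=(-\bar z_1,\bar z_0)$. If
$\gamma\in\SL(2,\C)$ has first column $z$, then
\[
  \ell_0(z)=\iota(\gamma)q_0
\]
depends only on $z$. This defines a morphism $\ell_0\colon\C^2\to Q$ with
$\ell_0(sz)=s\cdot\ell_0(z)$, which we call the \emph{principal line}.

\begin{lemma}
  \label{lem:sigma}
  The grading commutes with $W$ and contracts $Q$ to a point. There is an
  antiholomorphic automorphism $\sigma$ of $Q$ which commutes with $W$,
  intertwines the action of $G\times T_\C$ with its conjugate by $c$,
  covers $(x,y)\mapsto(-x^*,-y^*)$, and satisfies
  \[
    \sigma(s\cdot q)=\bar s\cdot\sigma q,\quad
    \sigma^2q=(-1)\cdot q,\quad
    \sigma^*\Omega=-\bar\Omega,\quad
    \sigma\ell_0(z)=\ell_0(jz).
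  \]
\end{lemma}

\begin{proof}
  The orbit $Gq_0$ is preserved by $\C^*$ and fixed pointwise by $W$, so
  these actions commute by rigidity. An element of $R_\lambda$ of degree
  $d$ in $b$ has degree $\ip{\lambda,h}+2d$. For dominant $\lambda$ this
  is positive unless the function is constant, and the other $\lambda$
  are reached by applying $W$.

  The element
  $n_0=\iota\begin{psmallmatrix}0&-1\\1&0\end{psmallmatrix}$ represents
  the longest element $w_0$ of $W$. Let $\sigma$ be the map
  $[g,b]\mapsto[c(g)n_0,\Ad(n_0^{-1})c(b)]$ followed by $w_0$. The
  formulae for $\sigma^*\Omega$ and $\sigma\ell_0$, and the effect on
  $G\times T_\C$ and $X$, are direct calculations. The remaining
  identities hold on $Gq_0$, and hence everywhere by rigidity.
\end{proof}

\section{Stratification}
\label{sec:strata}

We next describe the GIT quotients of $Q$ by $T_\C$ and use them to
stratify $Q$. These quotients are also treated in \cite{BG}; we include
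the short arguments because we need the local structure of $Q$ as well.

All parabolic and Levi subgroups will contain $T_\C$, but parabolics need
not contain $B$. If $P$ has Levi subgroup $L$, we write $P'$ and $L'$ for
the commutator subgroups, $\pf=\zf\oplus\lf'\oplus\uf$ with $\zf$ the
centre of $\lf$, and
\[
  T^L=T_\C\cap L',\qquad \zf_\R=\zf\cap\af .
\]
For $\chi\in\af$ let $P_\chi$ be the parabolic whose roots are those with
$\alpha(\chi)\geqslant0$. Let $Y_P$ be the variety of triples
$(gP,x,y)\in G/P\times\gf\times\hf$ such that $\Ad(g^{-1})x$ lies in
$\pf$ and the semisimple part of its $\lf$-component is $L$-conjugate to
$y$. We call $gP$ the \emph{flag} of such a point. Thus $Y_G=X$, and for
$P_1\subset P$ there is a proper surjection $Y_{P_1}\to Y_P$.

For $q\in Q$ let $C(q)\subset\af$ be the polyhedral cone spanned by the
weights $\lambda$ such that $R_\lambda$ does not vanish at $q$, and let
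$C^\circ(q)$ be its relative interior. We write $Q(L')$ and $X(L')$ for
the analogues of $Q$ and $X$ for the simply connected group $L'$.

\begin{lemma}
  \label{lem:chart}
  For a weight $\lambda$, the open set $Q_P=\{q:\lambda\in C(q)\}$
  depends only on $P=P_\lambda$. It is the Hamiltonian reduction
  \[
    Q_P\cong G\times_{P'}\bigl(Q(L')\times_{\lf'}\pf\bigr)
  \]
  of $T^*G\times Q(L')$ by $P'$, with $T^L$ acting through $Q(L')$. The
  map $(\mu,\nu)$ lifts to a good quotient $Q_P\to Y_P$ by $T_\C$.
\end{lemma}

\begin{proof}
  Using $W$ we may take $\lambda$ dominant. Let $v_\lambda$ be a highest
  weight vector of unit length in the irreducible representation of
  highest weight $\lambda$, and let $F_\lambda$ be the extension to $Q$
  of $[g,b]\mapsto gv_\lambda$. For $f\in R_{n\lambda}$ the ratio
  $\abs f/\abs{F_\lambda}^n$ is a continuous function on
  $G\times_B\bmf$, which is proper over $X$. Hence, locally on $Q$,
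  \begin{equation}
    \label{eq:F}
    \abs f\leqslant\text{const}\cdot\abs{F_\lambda}^n .
  \end{equation}
  So $Q_P=\{F_\lambda\ne0\}$. This is the set where $F_\varpi\neq0$ for
  all fundamental weights $\varpi$ which are characters of $P$, and these
  $F_\varpi$ define an affine morphism $Q_P\to G/P'$. The fibre of
  $G\times_N\bmf$ over the base point of $G/P'$ is
  $T^*(L'/(N\cap L'))\times_{\lf'}\pf$, and taking its affine closure
  gives the description of $Q_P$. The Poisson structures agree on
  $G\times_N\bmf$ by reduction in stages. Taking $T_\C$-invariants
  relative to $G/P$ gives $G\times_P(X(L')\times_{\lf'}\pf)=Y_P$.
\end{proof}

We abbreviate $Q_{P_\chi}$ and $Y_{P_\chi}$ to $Q_\chi$ and $Y_\chi$. By
the lemma $C(q)$ is a union of faces of Weyl chambers. So the usual
criteria for torus actions hold for all $\chi\in\af$, rational or not: we
have $q\in Q_\chi$ if and only if $\chi\in C(q)$, and $T_\C q$ is a
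closed orbit in $Q_\chi$ if and only if $\chi\in C^\circ(q)$.

For a point $(gP,x,y)$ of $Y_P$, the $\lf$-component of $\Ad(g^{-1})x$ is
$L$-conjugate to $y+n$, where $n$ lies in a well-defined nilpotent orbit
$O$ of $M=L\cap Z(y)$. We call $(M,O)$ the \emph{type} of the point. It
is \emph{reduced} if $O$ is regular in no simple factor of $M$. In
general its \emph{reduction} $(M_1,O_1)$ is obtained by replacing each
simple factor in which $O$ is regular by its maximal torus.

\begin{lemma}
  \label{lem:fibre}
  Let $p\in Y_P$ have type $(M,O)$, with reduction $(M_1,O_1)$, and let
  $P_1\subset P$ have Levi subgroup $L_1$. If $L_1\supset M$, or if
  $L_1=M_1$, then just one point $p_1\in Y_{P_1}$ lies over $p$. Its type
  is $(M,O)$ or $(M_1,O_1)$ respectively. The fibre of $Q_P$ over $p$
  equals the fibre of $Q_{P_1}$ over $p_1$.
\end{lemma}

\begin{proof}
  A semisimple element of $\pf_1$ is $P_1$-conjugate to its Levi
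  component. So the points over $p$ correspond to the cosets
  $m(M\cap P_1)$, $m\in M$, with $\Ad(m^{-1})n\in\pf_1$. In the first
  case there is only one coset. In the second there is one solution,
  since a regular nilpotent lies in a unique Borel subalgebra. Thus
  $Y_{P_1}\to Y_P$ is finite over an affine neighbourhood of $p$. The
  preimage of this neighbourhood in $Q_{P_1}$ is affine, and its
  complement in the preimage in $Q_P$ has codimension at least two, so is
  empty.
\end{proof}

\begin{lemma}
  \label{lem:fixed}
  The map $(\mu,\nu)$ identifies the fixed locus of $T_\C$ in $Q$ with
  the variety of pairs $(n,0)$, where $n$ is nilpotent and regular in no
  simple factor.
\end{lemma}

\begin{proof}
  We may assume that $G$ is simple. The fixed locus embeds in
  $Q\symp T_\C$. By Lemma~\ref{lem:fibre}, a point with $\nu\ne0$ or with
  $\mu$ regular lies in $Q_P$ for some $P\ne G$, so is not fixed.

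  Let $n$ be a non-regular nilpotent and let $T_\C q$ be the closed orbit
  over $(n,0)$, so that $C(q)$ is a linear subspace. If it is non-zero
  then, after applying $W$, there are a dominant weight $\lambda\ne0$ and
  $f_\pm\in R_{\pm\lambda}$ such that the invariant $f_+f_-$ is non-zero
  at $(n,0)$. The line bundle on $G/B$ defined by $\lambda$ is then
  trivial on the Springer fibre of $n$. But the Richardson orbit of the
  minimal parabolic attached to any simple root $\alpha$ is the
  subregular orbit, whose closure contains $n$
  \cite[Chapters 4 and 7]{CM}. So the Springer fibre contains a line on
  which the bundle has degree $\pm\ip{\lambda,\alpha^\vee}$. This forces
  $\lambda=0$, a contradiction. Hence $C(q)=0$ and $q$ is fixed.
\end{proof}

Let $(L,O)$ be reduced and let $P$ have Levi subgroup $L$. By
Lemmas~\ref{lem:chart} and~\ref{lem:fixed}, the $T^L$-fixed points of
$Q_P$ whose image in $Y_P$ has type $(L,O)$ form the smooth variety
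\begin{equation}
  \label{eq:SP}
  S_P(O)\cong G\times_{P'}(\zf+O+\uf).
\end{equation}
It is a principal $T_\C/T^L$-bundle over $G\times_P(\zf+O+\uf)$.

\begin{definition}
  The \emph{stratum} $S(L,O)$ is the union of the $S_P(O)$ over all
  parabolics $P$ with Levi subgroup $L$. We call $S(T_\C,0)$ the
  \emph{open stratum}.
\end{definition}

\begin{proposition}
  \label{prop:strata}
  \leavevmode
  \begin{enumerate}
  \item Each $S(L,O)$ is a smooth, connected, locally closed subvariety,
    on which the Poisson bracket induces a symplectic form $\Omega$
    satisfying \eqref{eq:moment}.
  \item For any $P$, the closed $T_\C$-orbit of $Q_P$ over a point of
    $Y_P$ lies in the stratum labelled by the reduction of its type.
  \item The variety $Q$ is the disjoint union of the strata. Closures of
    strata and symplectic leaves of $Q$ are unions of strata.
  \end{enumerate}
\end{proposition}

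\begin{proof}
  By Lemma~\ref{lem:fibre} applied to $P\subset G$, the dense open part
  of $S_P(O)$ where $Z(\nu)=L$ is independent of $P$. Let $\Sigma_O$ be
  its closure in $Q$. Then $\Sigma_O\cap Q_P$ is the union of the
  $S_P(O')$ with $O'\subset\overline O$. Removing the $\Sigma_{O'}$ with
  $O'\subset\overline O\setminus O$ from $\Sigma_O$ therefore gives a
  locally closed set in which every $S_P(O)$ is open. The brackets of
  $T^L$-invariant functions make the fixed locus of $T^L$ a Poisson
  variety. In it $S_P(O)$ is the Poisson subvariety obtained by reducing
  $T^*G\times O$ by $P'$, so is symplectic. This proves (i).

  For (ii), Lemma~\ref{lem:fibre} lets us assume that the type is $(L,O)$
  and is reduced. The fibre then meets $S_P(O)$ in one orbit, which is
  closed as it is the $T^L$-fixed locus of the fibre.

  Each $T_\C q$ is closed in some $Q_\chi$, so the strata cover $Q$. They
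  are disjoint because the stabiliser $T^L$ determines $L$, and the sets
  $\Sigma_O$ then determine $O$. Finally, the Hamiltonian vector fields
  of $T^L$-invariant functions span the tangent spaces of $S(L,O)$. They
  are tangent to all symplectic leaves, and to the closure of any stratum
  whose stabiliser lies in $T^L$. This gives the rest of (iii).
\end{proof}

Note that for $q\in S(L,O)$ the cone $C(q)$ spans $\zf_\R$.

\section{Nahm's equations}
\label{sec:nahm}

For triples $A\in(i\kf)^3$ and $\tau\in\af^3$ we shall always write
\[
  a=A_1,\quad x=A_2+iA_3,\qquad \chi=\tau_1,\quad y=\tau_2+i\tau_3 .
\]
We identify $A$ with the quadratic map
\[
  A[z]=\sum_kp_k(z)A_k=z_0^2\,x-2z_0z_1\,a-z_1^2\,x^*
\]
on $\C^2$, and likewise for $\tau$. These are the quadratic maps with
$A[jz]=-A[z]^*$, and the action of $\SU(2)$ on $z$ rotates the triples.
We say that $z$ is \emph{generic} for $\tau$ if $Z(\tau[z])=Z(\tau)$.
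This excludes finitely many points of $\PP^1$.

Nahm's equations are $\dot A_1=i[A_2,A_3]$ and its cyclic permutations,
that is,
\begin{equation}
  \label{eq:nahm}
  \dot x=-[a,x],\qquad \dot a=-\tfrac12[x,x^*].
\end{equation}
They are the downward gradient flow of $\phi=-\ip{A_1,i[A_2,A_3]}$. Let
$\cN$ be the set of $A$ for which the solution $A(t)$ with $A(0)=A$
exists and is bounded for $t\geqslant0$. We need the following estimates,
which are uniform over $\cN$.

\begin{lemma}
  \label{lem:decay}
  The set $\cN$ is closed. For $A\in\cN$ the solution converges to a
  commuting triple $A(\infty)$, and
  \[
    0\leqslant\phi(A(t))\leqslant C\min(\abs A^3,t^{-3}),\qquad
    \abs{A(t)-A(\infty)}\leqslant C/t,
  \]
  with $C$ independent of $A$.
\end{lemma}

\begin{proof}
  Each $\abs{A_k}^2$ has derivative $-2\phi$, and $\phi$ is
  non-increasing. So on a bounded solution $\phi$ decreases to $0$ and
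  $\abs{A(t)}\leqslant\abs A$. In particular $\cN$ is closed.

  We claim that $\abs\phi\leqslant C\abs{\nabla\phi}^{3/2}$ on
  $(i\kf)^3$. We may assume that $\abs{\nabla\phi}=1$ and
  $A_1=\sum c_k\varpi_k^\vee$, where the $\varpi_k^\vee$ are the
  fundamental coweights and $c_k\geqslant0$. The number
  $\ip{\varpi_k^\vee,[A_2,A_3]}$ is bounded. It involves only the
  components of $A_2,A_3$ along roots with $\alpha(\varpi_k^\vee)\ne0$,
  and these are $O(1/c_k)$ since $[A_1,A_2]$ and $[A_1,A_3]$ are bounded.
  So $\abs\phi\leqslant C\sum c_k\min(1,c_k^{-2})$, which is bounded, as
  claimed.

  Along the flow we now have $\phi^{4/3}\leqslant-C\dot\phi$ and, while
  $\phi>0$, $\abs{\dot A}\leqslant-C\frac d{dt}\phi^{1/3}$. The estimates
  follow by integration.
\end{proof}

It follows that $A(\infty)$ is continuous in $A$. Put
\[
  \cN(\tau)=\{A\in\cN:A(\infty)\in\Ad(K)\tau\},\qquad
  \tN=\{(A,\tau):A\in\cN(\tau)\}.
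\]
The set $\tN$ is closed and is preserved by rotations and positive
scalings. On it we have $(A[z],\tau[z])\in X$ for all $z$, and
\begin{equation}
  \label{eq:conserved}
  \abs A^2-\abs\tau^2=3\bigl(\abs a^2-\abs\chi^2\bigr)
  =\tfrac32\bigl(\abs x^2-\abs y^2\bigr).
\end{equation}
In particular $(A,\tau)\mapsto(x,\tau)$ is proper on $\tN$.

We recall the theorem of Kronheimer, Biquard and Kovalev
\cite{Kr-ss,Kr-nil,Biquard,Kovalev}; see also \cite[\S2]{Bielawski}.

\begin{theorem}
  \label{thm:KBK}
  For each $\tau\in\af^3$ and each nilpotent orbit $O$ of $Z(\tau)$ there
  is a hyperk\"ahler manifold $\cM(\tau,O)$ with a $K$-action, whose
  moment map $A$ takes values in $\cN(\tau)$. If $z$ is generic for
  $\tau$, then $A[z]$ is a biholomorphism onto the adjoint orbit through
  $\tau[z]+O$, for the complex structure in which $\sum p_k(z)\omega_k$
  is holomorphic.
\end{theorem}

We regard $\cM(\tau,O)$ as a subset of $\cN(\tau)$. Our conventions for a
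hyperk\"ahler metric $\met$ are $\omega_k=\met(I_k\cdot,\cdot)$ and
$\omega_k(\sX_\xi,\cdot)=d\ip{A_k,i\xi}$ for $\xi\in\kf$. Thus
$\sX_b=I_1\sX_{-ib}$ is the gradient of $\ip{a,b}$ for $b\in i\kf$. When
$(1,0)$ is generic, \eqref{eq:nahm} shows that the Nahm flow on
$\cM(\tau,O)$ is that of $-\sX_a$, the downward gradient of
$\frac12\abs a^2$ (cf.~\cite{Bielawski}).

The non-generic complex structures are known to give bundles over flag
manifolds \cite{Kr-ss,Biquard}. We need a form of this which allows
$\tau$ and $O$ to vary, so we derive it from Theorem~\ref{thm:KBK}. The
convexity argument for injectivity is Donaldson's \cite{Donaldson}.

\begin{lemma}
  \label{lem:flag}
  For each $\tau$ there is an injective map
  $\Pi\colon\cN(\tau)\to Y_\chi$ such that $\Pi(A)$ lies over $(x,y)$. If
  $(A_n,\tau_n)\to(A,\tau)$ in $\tN$, then $\Pi(A)$ is the limit of a
  sequence of points of $Y_\chi$ lying over $(x_n,y_n)$.
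\end{lemma}

\begin{proof}
  Put $P=P_\chi$ and write $A(\infty)=\Ad(k)\tau$. Solve $\dot u=-a(t)u$
  in $G$ with $u(0)=1$, so that $x(t)=\Ad(u(t))x$, and consider the flow
  $p(t)=u(t)p(0)$ on $G/P$. The limiting vector field $-\sX_{a(\infty)}$
  vanishes at $kP$, with positive definite Hermitian linearisation. So
  there are a small closed coordinate ball $D$ about $kP$ and a time
  $t_0$ such that, for times beyond $t_0$, the backward flow maps $D$
  into itself and contracts it at a uniform exponential rate. Hence
  exactly one trajectory stays in $D$ for $t\geqslant t_0$, and it
  converges to $kP$. The value of $\sX_{x(t)}$ at $p(t)$ is a bounded
  solution of the linearised flow, so it vanishes. As
  $(p(t),x(t))=u(t)(p(0),x)$ tends to $k(P,y)$, we get a point
  $\Pi(A)=(p(0),x,y)$ of $Y_P$.

  By Lemma~\ref{lem:decay} the same $D$, $t_0$ and rate serve for $A_n$
  when $n$ is large, so the corresponding points $p_n(0)$ tend to $p(0)$.
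  We have $A_n(\infty)=\Ad(k_n)\tau_n$ with $k_nP\to kP$. The trajectory
  $p_n(t)$ converges to the unique zero $k_nP$ of $\sX_{a_n(\infty)}$ in
  $D$, and as before $(p_n(0),x_n,y_n)\in Y_P$.

  Suppose that $\Pi(A)=\Pi(\tilde A)$, with flag $k_0P$, $k_0\in K$.
  Write $u(t)k_0=\kappa(t)m(t)$, where $\kappa$ is the horizontal lift of
  $p(t)$ to $K$ starting at $k_0$ and $m(t)\in P$. Then
  $\dot mm^{-1}\to-\chi$, and similarly for $\tilde m$. We work in the
  adjoint representation. There $\tilde mm^{-1}$ lies in the space of
  block triangular matrices on which $[\chi,\cdot]$ is non-negative, so
  it grows subexponentially. The same is then true of
  $s=\tilde uu^{-1}\in\End\gf$. Define operators on $\End\gf$ by
  $\mathbf as=\tilde as-sa$ and $\mathbf xs=\tilde xs-sx$. They satisfy
  \eqref{eq:nahm}, while $\dot s=-\mathbf as$ and $\mathbf xs=0$. Hence
  \[
    \tfrac d{dt}\abs s^2=-2(\mathbf as,s),\qquad
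    \tfrac{d^2}{dt^2}\abs s^2=4\abs{\mathbf as}^2+\abs{\mathbf x^*s}^2 .
  \]
  So $\log\abs s$ is convex and sublinear, and therefore non-increasing.
  As $\det s=1$ we also have $\abs s\geqslant\abs{s(0)}$. Thus $\abs s$
  is constant, $\mathbf as=0$, and $\tilde a=a$.
\end{proof}

If $(1,0)$ is generic for $\tau$, then $Y_\chi\to X$ is injective over
$y$ by Lemma~\ref{lem:fibre}, so $A\in\cN(\tau)$ is determined by $x$.
Since we can always rotate to this case, $\cN(\tau)$ is the disjoint
union of the $\cM(\tau,O)$.

For arbitrary $\tau$ and small $\zeta\ne0$ the point $(1,\zeta)$ is
generic. Let $\Pi^\zeta(A)$ be the unique point of $Y_\chi$ over
$(A[1,\zeta],\tau[1,\zeta])$, and put $\Pi^0=\Pi$. Applying
Lemma~\ref{lem:flag} to rotated triples shows that $\Pi^\zeta(A)$ is
continuous in $(A,\zeta)$.

\begin{proposition}
  \label{prop:Pi}
  The map $\Pi$ is a bijection from $\cN(\tau)$ to the fibre of $Y_\chi$
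  over $y$. It takes $\cM(\tau,O)$ onto the set of points of type
  $(Z(\tau),O)$ in this fibre.
\end{proposition}

\begin{proof}
  Choose $P\subset P_\chi$ with Levi subgroup $Z(\tau)$. By
  Lemma~\ref{lem:fibre} the proper map $Y_P\to Y_\chi$ is bijective over
  $\tau[1,\zeta]$ for all small $\zeta$, including $0$, so we may work in
  $Y_P$. The union of the $\cM(\tau,O')$ with $O'\subset\overline O$ is
  closed in $\cN(\tau)$, and for $\zeta\ne0$ it is mapped by $\Pi^\zeta$
  onto $G\times_P(\tau[1,\zeta]+\overline O+\uf)$. By continuity and the
  bound \eqref{eq:conserved}, the same holds for $\zeta=0$. The result
  follows because $\Pi$ is injective.
\end{proof}

\begin{corollary}
  \label{cor:approx}
  Let $(A,\tau)\in\tN$ with $(1,0)$ generic for $\tau$. If
  $\tau_n\to\tau$, $x_n\to x$ and $(x_n,y_n)\in X$, then the $x_n$ come
  from triples $A_n\in\cN(\tau_n)$ converging to $A$.
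\end{corollary}

\begin{proof}
  The $A_n$ exist by the proposition and are bounded by
  \eqref{eq:conserved}. Any limit lies in $\cN(\tau)$ and has the same
  $x$ as $A$.
\end{proof}

\section{Twistor lines}
\label{sec:lines}

A \emph{real line} in $Q$ is a morphism $\ell\colon\C^2\to Q$ with
$\ell(sz)=s\cdot\ell(z)$ and $\ell(jz)=\sigma\ell(z)$. Composing with
homogeneous generators of $R$ embeds the real lines as a closed subset of
a finite-dimensional space of polynomials. A real line determines triples
$A$ and $\tau$ by $\mu\ell(z)=A[z]$ and $\nu\ell(z)=\tau[z]$. For the
principal line, $(a,x)=(h/2,e)$ and $\tau=0$; this pair lies in $\tN$,
with $A(t)=A/(1+t)$.

\begin{definition}
  Let $\tN^\circ\subset\tN$ be the open set where $A[z]$ is regular for
  all $z\ne0$. The space $\cL$ of \emph{twistor lines} is the closure of
  the set of real lines with $(A,\tau)\in\tN^\circ$.
\end{definition}

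The groups $K\times(T\rtimes W)$ and $\HH^*=\R_{>0}\times\SU(2)$ act on
$\cL$, by composition on the left and on the right.

\begin{lemma}
  \label{lem:lift}
  The map $\cL\to\tN$ is proper and surjective.
\end{lemma}

\begin{proof}
  Let $f\in R_\lambda$ be homogeneous. Then
  $\overline{f\circ\sigma}\in R_{-\lambda}$, so the product of the two is
  a function on $X$. Thus $(A,\tau)$ bounds the product of the
  polynomials $f(\ell(z))$ and $\overline{f(\ell(jz))}$. These have fixed
  degree and equal norms on the unit sphere, so each is bounded. This
  proves properness.

  A point of $\tN^\circ$ pulls $Q^\circ\to X^\circ$ back to a holomorphic
  principal $T_\C$-bundle over $(\C^2\setminus0)/\C^*=\PP^1$, with an
  involution induced by $(j,\sigma)$. Its lifts to real lines are the
  invariant holomorphic sections. The degree of the bundle is locally
  constant on $\tN^\circ$. When it is zero the sections form a
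  $T_\C$-torsor, on which the involution reads $t\mapsto c(t)t_0$ with
  $t_0\in(\R^*)^{\dim T}$. There is a fixed point exactly when the
  components of $t_0$ are positive. So the set of points which lift is
  open and closed in $\tN^\circ$. It contains the principal triple.

  Let $y$ be regular. Corollary~\ref{cor:approx}, with $\tau_n=\tau/n$
  and $x_n=e+y/n$, gives points of $\cN(\tau/n)$ tending to the principal
  triple. On rescaling we find a point of $\cN(\tau)=\cM(\tau,0)$ which
  lies in $\tN^\circ$ and lifts. Now $A[z]$ can fail to be regular only
  for the finitely many non-generic $z\in\PP^1$, and for each it does so
  on a proper analytic subset of $\cM(\tau,0)$ in the corresponding
  complex structure. The complement of these subsets is connected and
  dense, so all its points lift. By Corollary~\ref{cor:approx} and
  rotation, the points so obtained are dense in $\tN$. Surjectivity now
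  follows from properness.
\end{proof}

\begin{proposition}
  \label{prop:line}
  Let $\ell\in\cL$ have $A\in\cM(\tau,O')$, and let $(L,O)$ be the
  reduction of $(Z(\tau),O')$. Then $\ell(1,0)$ lies in the closed
  $T_\C$-orbit of $Q_\chi$ over $\Pi(A)$, and $\ell(z)\in S(L,O)$ for all
  $z\ne0$. The pair $(A,\tau)$ determines $\ell$ up to the action of $T$.
\end{proposition}

\begin{proof}
  Using $W$, we may assume that $P_\chi=P_\lambda$ for a dominant weight
  $\lambda$. Let $\ell$ be the limit of lines $\ell_n$ lying over
  $\tN^\circ$. The flag of a point $q\in Q_\chi$ is the line spanned by
  $F_\lambda(q)$. Choose a linear form $\beta$ which is non-zero on a
  compact neighbourhood of the flag of $\Pi(A)$. Since $Y_\chi\to X$ is
  bijective over $X^\circ$, Lemma~\ref{lem:flag} shows that the flag of
  $\ell_n(1,\zeta)$ is in this neighbourhood for all large $n$ and all
  $\zeta$ in a fixed small disc. So $\beta F_\lambda\ell_n(1,\zeta)$ has
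  no zeros in the disc. Its limit is not identically zero, because
  $\ell(1,\zeta)\in Q_\chi$ for generic $\zeta$ by Lemma~\ref{lem:fibre}.
  By Hurwitz's theorem the limit has no zeros. Hence $\ell(1,0)$ lies in
  $Q_\chi$, over $\Pi(A)$.

  By reality, the set of weights $\lambda'$ for which $R_{\lambda'}$ does
  not vanish identically on $\ell$ is stable under change of sign. So for
  all but finitely many $z\in\PP^1$ the orbit $T_\C\ell(z)$ is closed in
  $Q$, and lies in $S(L,O)$ by Proposition~\ref{prop:strata}(ii).
  Therefore $T^L$ fixes $\ell$. The closed orbit over $\Pi(A)$ also lies
  in $S(L,O)$, by Proposition~\ref{prop:Pi}. It is in the closure of
  $T_\C\ell(1,0)$ and its dimension is no smaller, so the two orbits
  coincide. Rotation gives the same conclusion at every $z$.

  Two twistor lines over $(A,\tau)$ thus differ by a holomorphic map
  $\PP^1\to T_\C/T^L$. This is constant, and by reality it lies in the
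  image of $T$.
\end{proof}

In particular $\chi\in C^\circ(\ell(1,0))$. The converse is a statement
of Kempf--Ness type.

\begin{corollary}
  \label{cor:KN}
  For $q\in S(L,O)$ and $\chi\in C^\circ(q)$ there are unique
  $\ell_{q,\chi}\in\cL$ and $\psi(q,\chi)\in\zf_\R$ such that
  $\ell_{q,\chi}$ has $\tau_1=\chi$ and
  \[
    \ell_{q,\chi}(1,0)=\exp\bigl(\psi(q,\chi)\bigr)q\in T_\C q .
  \]
  If $(q_n,\chi_n)\to(q,\chi)$, with $q_n\in Q$ and
  $\chi_n\in C^\circ(q_n)$, then $\ell_{q_n,\chi_n}\to\ell_{q,\chi}$ and
  the orthogonal projection of $\psi(q_n,\chi_n)$ to $\zf_\R$ tends to
  $\psi(q,\chi)$.
\end{corollary}

\begin{proof}
  The image of $q$ in $Y_\chi$ is $\Pi(A)$ for a unique $A$. So the first
  claim follows from Lemma~\ref{lem:lift} and
  Proposition~\ref{prop:line}. The lines $\ell_{q_n,\chi_n}$ are bounded,
  by \eqref{eq:conserved} and Lemma~\ref{lem:lift}. If $\ell$ is a limit,
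  then $\ell(1,0)$ and $q$ have closed orbits in $Q_\chi$ and the same
  image in $Y_\chi$, so $\ell(1,0)=tq$ with $t\in T_\C$. Whenever
  $R_\lambda$ does not vanish at $q$ we get
  $\exp\ip{\lambda,\psi(q_n,\chi_n)}\to\lambda(t)$ along the
  subsequence. These $\lambda$ generate the characters of $T_\C/T^L$, and
  the second claim follows.
\end{proof}

Fix a stratum $S=S(L,O)$ and let $\cL_S$ be the set of twistor lines
lying in it. Each $\ell\in\cL_S$ is a real holomorphic section of
$(S\times(\C^2\setminus0))/\C^*\to\PP^1$. Let $E$ be its normal bundle.
The torus action and its moment map give a complex
\begin{equation}
  \label{eq:complex}
  \zf\otimes\cO\xrightarrow{\ \sY\ }E
  \xrightarrow{\ d\nu\ }\zf\otimes\cO(2),
\end{equation}
in which the first map is fibrewise injective and the second is
surjective. Let $\bar E$ be the cohomology in the middle.

\begin{proposition}
  \label{prop:smooth}
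  The bundle $\bar E$ is a sum of copies of $\cO(1)$. The space $\cL_S$
  is a manifold whose tangent space at $\ell$ consists of the real
  sections of $E$. The map $\tau\colon\cL_S\to\zf_\R^3$ is a submersion,
  and $\psi$ is smooth on the open set
  $\{(q,\chi)\in S\times\zf_\R:\chi\in C^\circ(q)\}$.
\end{proposition}

\begin{proof}
  Let $A\in\cM=\cM(\tau,O')$ and choose $P\subset P_\chi$ with Levi
  subgroup $L$. By Proposition~\ref{prop:Pi} and Lemma~\ref{lem:fibre},
  for small $\zeta$ the map $\Pi^\zeta$ lifts uniquely to an injection
  \[
    \cM\to G\times_P(\tau[1,\zeta]+O+\uf)\subset S_P(O)/T_\C
  \]
  between manifolds of the same dimension. These maps define a continuous
  map on the part of the twistor space of $\cM$ over a disc. It is
  holomorphic for $\zeta\neq0$, as it is the unique lift of
  $A[1,\zeta]$, and hence holomorphic everywhere. So it is an open
  embedding on each fibre. This identifies $\bar E$ near $\zeta=0$ with
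  the normal bundle of the twistor line of $A\in\cM$. We may do the same
  near every point of $\PP^1$, and the identifications agree because at
  generic points they are induced by $d\mu$. The first claim follows.

  Thus $H^1(E)=0$, and $E/(\zf\otimes\cO)$ is isomorphic to
  $\bar E\oplus(\zf\otimes\cO(2))$. By Kodaira's theorem \cite{Kodaira}
  the real sections near $\ell$ form a manifold with the stated tangent
  space, on which $\tau$ is a submersion. A real section of $\bar E$ is
  determined by its value at $\zeta=0$, and a real section of
  $\zf\otimes\cO(2)$ by its value there and its middle coefficient. So
  the map $(\ell(1,0),\chi)$ is a local diffeomorphism from this manifold
  modulo $T$ to $(S_P(O)/T_\C)\times\zf_\R$. The condition
  $\chi\in C^\circ(q)$ is open on $S\times\zf_\R$, since
  $C(q')\supset C(q)$ for $q'$ near $q$. By Corollary~\ref{cor:KN} the
  local inverse is given by $\ell_{q,\chi}$. Hence all nearby real
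  sections lie in $\cL_S$, and $\psi$ is smooth.
\end{proof}

The form $\Omega$ pairs $E$ with itself into $\cO(2)$. Writing
$\ev_z(\ell)=\ell(z)$ and using $\sigma^*\Omega=-\bar\Omega$, we obtain
closed real two-forms $\omega_k$ on $\cL_S$ such that
\begin{equation}
  \label{eq:forms}
  \ev_z^*\Omega=\sum_kp_k(z)\,\omega_k .
\end{equation}
By \eqref{eq:moment}, $A$ and $\tau$ are moment maps for $K$ and $T$. The
fibres of $\tau$ on $\cL_S/T$ are the manifolds $\cM(\tau,O')$, and the
$\omega_k$ descend to their K\"ahler forms. Indeed, for generic $z$ both
triples give the unique invariant holomorphic form on the adjoint orbit
with moment map $A[z]$.

\section{Positivity}
\label{sec:positivity}

We do not yet know that the $\omega_k$ are non-degenerate. This will be
decided by
\[
  V=\frac{\partial\psi}{\partial\chi}\in\End(\zf_\R),
\]
which depends only on $T_\C q$ and $\chi$, and so is a smooth function on
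$\cL_S/T$.

\begin{lemma}
  The endomorphism $V$ is symmetric.
\end{lemma}

\begin{proof}
  Let $s_\eta$ be the derivative of $\ell_{q,\chi}$ as $\chi$ moves in
  the direction $\eta$. Then $d\nu(s_\eta)=-2\zeta\eta$, and
  $s_\eta-\sY_{V\eta}$ vanishes at $\zeta=0$. By \eqref{eq:moment},
  \[
    \Omega(s_\eta,s_{\eta'})
    =-2i\zeta\bigl(\ip{V\eta,\eta'}-\ip{\eta,V\eta'}\bigr)+O(\zeta^2).
  \]
  But the coefficient of $\zeta$ is $-2\omega_1(s_\eta,s_{\eta'})$, which
  is real.
\end{proof}

Fix a unit vector $\eta\in\zf_\R$, and put $v=\ip{V\eta,\eta}$ and
$t_k=\ip{\tau_k,\eta}$. Let $\cB\subset\cL_S/T$ be a submanifold obtained
by fixing the components of $\tau$ orthogonal to $\eta$. The map
$(t_1,t_2,t_3)\colon\cB\to\R^3$ is a submersion with hyperk\"ahler
fibres. We write $\met$, $I_k$, $\nabla$ and
$\Delta=\operatorname{div}\nabla$ for the structures on the fibres. The
next calculation is a fibred version of the Gibbons--Hawking ansatz
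\cite{GH}, arranged so that we never divide by $v$.

\begin{lemma}
  \label{lem:GH}
  \leavevmode
  \begin{enumerate}
  \item There are vector fields $D_1,D_2,D_3$ on $\cB$ with
    $D_kt_l=\delta_{kl}$ and $\sum_kD_k^2v=-3\abs{\nabla v}^2$.
  \item On each fibre $\Delta v\leqslant0$.
  \item On a fibre where $y$ is regular, the derivative of $v$ along the
    Nahm flow is at most $1$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Take the preimage of $\cB$ in $\cL_S$ and divide locally by the torus
  directions orthogonal to $\eta$, which are null there for the
  $\omega_k$. The tangent space of the quotient consists of the real
  sections of the symplectic bundle
  \[
    E_\eta=d\nu^{-1}\bigl(\eta\otimes\cO(2)\bigr)\big/
    \bigl(\eta^\perp\otimes\cO\bigr).
  \]
  Since $\cO(-1)$ has no cohomology, $\bar E$ lifts uniquely to a
  subbundle of $E_\eta$ on which $d\nu$ vanishes. Its symplectic
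  complement is an extension of $\cO(2)$ by $\cO$. So the tangent space
  splits, orthogonally for all the $\omega_k$, as $H\oplus H'$. Here $H$
  projects isomorphically to the tangent space of the fibre, and $H'$ is
  four-dimensional. The latter contains $D_0=\sY_{-i\eta}$, which
  satisfies $\omega_k(D_0,\cdot)=dt_k$.

  Choose a one-form $\theta$ vanishing on $H$ with $\theta(D_0)=1$. On
  $H'$ we can write $\omega_k=\theta\wedge dt_k+\sum_lc_{kl}\,{*dt_l}$,
  where $*$ is the Hodge star of $\R^3$. The square of
  $\sum p_k(z)\omega_k$ vanishes on $H'$ for all $z$, so the symmetric
  part of $(c_{kl})$ is a scalar $\tilde v$. The skew part vanishes for a
  unique choice of $\theta$, which is therefore invariant. We obtain
  \begin{equation}
    \label{eq:ansatz}
    \omega_1=\theta\wedge dt_1+\tilde v\,dt_2\wedge dt_3+\omega^H_1
  \end{equation}
  and its cyclic permutations, where $\omega_k^H$ has kernel $H'$. Let
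  $D_0,\dots,D_3$ be the basis of $H'$ dual to $\theta,dt_1,dt_2,dt_3$.
  At $\zeta=0$ the section $D_1$ is killed by $d\nu$, so is a multiple of
  $D_0$. Contracting with $\omega_2+i\omega_3$ shows that it equals
  $i\tilde vD_0=\tilde v\,\sY_\eta$ there. Hence on $\cB$ the field $D_1$
  moves $\chi$ in the direction $\eta$ with $q$ fixed, and $\tilde v=v$.

  The forms $F=d\theta$ and $\omega_k^H$ descend to $\cB$, and
  \eqref{eq:ansatz} gives
  \begin{equation}
    \label{eq:closed}
    F\wedge dt_1+dv\wedge dt_2\wedge dt_3+d\omega^H_1=0 .
  \end{equation}
  Put $U_1=[D_2,D_3]$, and so on cyclically; these fields are tangent to
  the fibres. Let $U$ be any field tangent to the fibres. Evaluating
  \eqref{eq:closed} on $(D_1,D_2,D_3)$, $(D_2,D_3,U)$ and $(D_1,D_2,U)$
  gives
  \[
    F(D_2,D_3)=-D_1v,\quad \omega_1^H(U_1,U)=Uv,\quad
    F(D_2,U)=\omega_1^H(U_3,U).
  \]
  With their cyclic permutations these yield
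  \begin{equation}
    \label{eq:FD}
    U_k=-I_k\nabla v,\qquad F(D_k,U)=\met(I_k\nabla v,U).
  \end{equation}
  Now (i) follows from
  \[
    0=dF(D_1,D_2,D_3)=-\sum_kD_k^2v+\sum_kF(D_k,U_k).
  \]

  The flow of $D_1$ maps fibres to fibres. Denote derivatives along it by
  primes. On the fibres, \eqref{eq:closed} and its permutations give
  $\omega_1'=-F$ and $\omega_2'=\omega_3'=0$. So $I_1$ and the volume
  form are preserved. By \eqref{eq:FD} we have $\omega_1''=-dd^cv$, where
  $d^cv=\met(I_1\nabla v,\cdot)$. Regard these $(1,1)$-forms as Hermitian
  matrices. Differentiating $\log\det\omega_1$ twice gives
  \[
    \tr\bigl(\omega_1^{-1}dd^cv\bigr)
    =-\tr\bigl((\omega_1^{-1}\omega_1')^2\bigr)\leqslant0,
  \]
  which is (ii).

  For $b=i\xi\in i\kf$, the $K$-invariance of $v$ gives
  \[
    d\ip{a'',b}=-dd^cv(\sX_\xi,\cdot)=d\bigl(d^cv(\sX_\xi)\bigr)
    =-d(\sX_bv).
  \]
  As $K$ is semisimple, equivariance forces $\ip{a'',b}=-\sX_bv$. The
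  flow of $D_1$ fixes $x$ and $y$ and has $\chi'=\eta$, so
  differentiating \eqref{eq:conserved} twice gives
  $\ip{a'',a}+\abs{a'}^2=1$. Hence $-\sX_av\leqslant1$, which is (iii).
\end{proof}

We shall use a theorem of Li \cite[Theorem 4]{Li}: on a complete manifold
with non-negative Ricci curvature, the average of a bounded subharmonic
function over the ball of radius $r$ about a fixed point tends to its
supremum as $r\to\infty$.

\begin{proposition}
  \label{prop:nonneg}
  If $y$ is regular, then $V\geqslant0$ on $\cM=\cM(\tau,0)$.
\end{proposition}

\begin{proof}
  Here $\cM=\cN(\tau)$, and $\frac12\abs a^2$ is a proper function on it.
  Its derivative along its downward gradient flow is $-\phi$, so its
  gradient has squared length $\phi\leqslant C(1+\abs a^3)$. Hence $\cM$
  is complete. The Nahm flow has speed $\phi^{1/2}$, so by
  Lemma~\ref{lem:decay} the distance from $A$ to the compact set
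  $\Ad(K)\tau$ is at most $C\abs A^{1/2}$. The same lemma confines the
  time-one image $A(1)$ to a compact subset of $\cM$. Since
  $v(A)\geqslant v(A(1))-1$ by Lemma~\ref{lem:GH}(iii), the function $v$
  is bounded below. Thus $e^{-v}$ is bounded and subharmonic.

  We now use the principal line. It lies in the open stratum $S$, and
  near it $\cL_S/T$ is a smooth family of hyperk\"ahler manifolds over a
  neighbourhood of $0\in\af^3$, on which $v$ is smooth. So for large $r$
  the fibre over $r^{-2}\tau$ contains an open set on which $\abs A$ and
  $\abs v$ are bounded, and whose volume is bounded away from zero,
  uniformly in $r$. Dilation by $r$ multiplies $A$, $\tau$ and the metric
  by $r^2$, and $V$ by $r^{-2}$. We obtain open subsets of $\cM$ of
  volume at least $C^{-1}r^{\dim_\R\cM}$ on which
  \[
    \abs A\leqslant Cr^2,\qquad \abs v\leqslant Cr^{-2}.
  \]
  They lie in balls of radius $C'r$ about a fixed point. As $\cM$ is
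  Ricci-flat, Bishop's inequality shows that they fill at least a fixed
  proportion of these balls. By Li's theorem $\sup e^{-v}\leqslant1$.
\end{proof}

\begin{lemma}
  \label{lem:proper}
  The map $\ev\colon\cL\to Q$, $\ell\mapsto\ell(1,0)$, is proper.
\end{lemma}

\begin{proof}
  It is an equivariant map between closed cones with positive weights.
  The vertex of $Q$ is the stratum $S(G,0)$, so by
  Proposition~\ref{prop:line} only the constant line is mapped to it.
\end{proof}

\begin{theorem}
  \label{thm:positive}
  On every stratum $V$ is positive definite.
\end{theorem}

\begin{proof}
  Let $q\in S$ and $\chi,\tilde\chi\in C^\circ(q)$. Choose $q_n\to q$
  with $\nu(q_n)$ regular, so that $C(q_n)=\af$.
  Proposition~\ref{prop:nonneg} gives
  \[
    \ip{\psi(q_n,\tilde\chi)-\psi(q_n,\chi),\tilde\chi-\chi}\geqslant0 .
  \]
  By Corollary~\ref{cor:KN} the same holds for $q$. Hence $V\geqslant0$
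  on $\cL_S/T$.

  Suppose that $v=\ip{V\eta,\eta}$ vanishes at $\ell_{q,\chi}$, and take
  $\cB$ through this point. The operator $\Delta+\sum D_k^2$ is elliptic
  on $\cB$, and $v\geqslant0$ is a supersolution by Lemma~\ref{lem:GH}.
  By the strong maximum principle $v$ vanishes on a component of $\cB$.
  In particular it vanishes at $\ell_{q,\chi+s\eta}$ for $s$ in the open
  interval $J=\{s:\chi+s\eta\in C^\circ(q)\}$. As $V$ is symmetric and
  non-negative we have $V\eta=0$ at these points, so
  $\ell_{q,\chi+s\eta}(1,0)$ is a point $\tilde q$ independent of $s$.
  Then $\chi+J\eta$ is the intersection of the line $\chi+\R\eta$ with
  $\tau_1(\ev^{-1}(\tilde q))$, because the latter set is contained in
  $C^\circ(q)$. By Lemma~\ref{lem:proper} the interval $J$ is compact,
  which is absurd.
\end{proof}

\section{The hyperk\"ahler structure and torus reductions}
\label{sec:main}

We can now identify $Q$ with its space of twistor lines.

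\begin{proposition}
  \label{prop:homeo}
  The map $\ev\colon\cL\to Q$ is a homeomorphism, and restricts to a
  diffeomorphism $\cL_S\to S$ for each stratum.
\end{proposition}

\begin{proof}
  For $q\in S$, the map $\psi(q,\cdot)\colon C^\circ(q)\to\zf_\R$ has
  convex domain and positive definite derivative, so it is an open
  embedding. If $\psi(q,\chi_n)$ converges, then by
  Lemma~\ref{lem:proper} a subsequence of $\ell_{q,\chi_n}$ converges to
  a line through a point of $T_\C q$, and this line has
  $\chi\in C^\circ(q)$. So the image is closed, and $\psi(q,\cdot)$ is
  bijective. With Corollary~\ref{cor:KN} this shows that $\ev$ is
  bijective. Being proper, it is a homeomorphism. It is a local
  diffeomorphism on $\cL_S$ by the proof of
  Proposition~\ref{prop:smooth} and the invertibility of $V$.
\end{proof}

\begin{theorem}
  \label{thm:main}
  Let $K$ be a compact, connected, simply connected Lie group, and let
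  \[
    Q=(K_\C\times\bmf)\symp N=\coprod_{(L,O)}S(L,O)
  \]
  be the stratification of Proposition~\ref{prop:strata}. Each stratum
  carries a positive definite hyperk\"ahler metric, for which $I_1$ is
  the given complex structure and $\omega_2+i\omega_3=\Omega$. These
  metrics have the following properties.
  \begin{enumerate}
  \item The group $K\times(T\rtimes W)$ acts by hyperk\"ahler isometries,
    with $W$ permuting the strata. The hyperk\"ahler moment maps for $K$
    and $T$ are the restrictions of continuous maps
    $A\colon Q\to(i\kf)^3$ and $\tau\colon Q\to\af^3$.
  \item The $\C^*$-action extends to a continuous action of $\HH^*$ on
    $Q$, which commutes with $K\times(T\rtimes W)$ and preserves the
    strata. The subgroup $\SU(2)$ is isometric and rotates the complex
    structures, and $r\in\R_{>0}$ multiplies the metrics by $r^2$.
  \item For every $\tau\in\af^3$, the map $A$ is a homeomorphism from the
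    hyperk\"ahler reduction of $Q$ by $T$ at level $\tau$ onto
    $\cN(\tau)$. It identifies the non-empty reductions of the strata, as
    hyperk\"ahler manifolds, with the spaces $\cM(\tau,O')$ of
    Kronheimer, Biquard and Kovalev.
  \item The GIT quotient map is a homeomorphism from this reduction onto
    the fibre of $Y_{\tau_1}$ over $\tau_2+i\tau_3$. For $\tau_1=0$ this
    fibre is the Kostant variety.
  \end{enumerate}
\end{theorem}

\begin{proof}
  We transport the forms \eqref{eq:forms}, the maps $A$ and $\tau$, and
  the group actions from $\cL$ to $Q$ by Proposition~\ref{prop:homeo}.

  Let $\ell\in\cL_S$. The space of sections of $E$ vanishing at $0$ and
  $\infty$ is preserved by the real structure, and has no non-zero real
  element because $\ev$ is an immersion. So $H^0(E(-2))=0$. By
  \eqref{eq:complex} the degree of $E$ equals its rank, and hence $E$ is
  a sum of copies of $\cO(1)$. The twistor theorem of Hitchin, Karlhede,
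  Lindstr\"om and Ro\v cek \cite[\S3(F)]{HKLR} now shows that the
  $\omega_k$ are the K\"ahler forms of a hyperk\"ahler metric $\met$ on
  $S$, possibly indefinite.

  For $0\neq\eta\in\zf_\R$ the field $\sY_\eta$ is the gradient of
  $\ip{\chi,\eta}$, so
  \begin{equation}
    \label{eq:Vinv}
    \met(\sY_\eta,\sY_\eta)=\sY_\eta\ip{\chi,\eta}
    =\ip{V^{-1}\eta,\eta}>0 .
  \end{equation}
  Since $\tau$ is $T$-invariant, the tangent space to a $T$-orbit and its
  images under $I_1,I_2,I_3$ are mutually orthogonal. So $\met$ is
  positive definite on their sum. The orthogonal complement of the sum is
  isometric to the tangent space of the reduction, which is
  $\cM(\tau,O')$ by the end of \S\ref{sec:lines}. Thus $\met$ is positive
  definite.

  Statements (i) and (ii) follow from \eqref{eq:forms}. The map
  $\cL/T\to\tN$ is a proper continuous bijection, by Lemma~\ref{lem:lift}
  and Proposition~\ref{prop:line}, and this completes the proof of (iii).
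  The map in (iv) is continuous and equals $\Pi$. It is bijective by
  Proposition~\ref{prop:Pi} and proper by \eqref{eq:conserved}.
\end{proof}

\begin{remark}
  Any compact connected group has the form $(K\times T_0)/\Gamma$, with
  $K$ simply connected, $T_0$ a torus and $\Gamma$ finite and central.
  Its implosion is $(Q\times T^*(T_0)_\C)/\Gamma$. The second factor is
  flat and $\Gamma$ acts by hyperk\"ahler isometries. So this too is a
  stratified hyperk\"ahler space, once the strata are subdivided by
  $\Gamma$-orbit type.
\end{remark}

\section{The potential and examples}
\label{sec:potential}

We first compute $V$ over the constant solutions of Nahm's equations. The
answer is the matrix of the hypertoric variety of the root hyperplanes,
whose role in implosion was found in \cite{DKS-toric} for $\SU(n)$ and
predicted in \cite[\S8]{DKS-twistor} in general. We regard $\alpha(\tau)$
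as a vector in Euclidean $\R^3$.

\begin{lemma}
  \label{lem:constant}
  At a point where $A=\tau$ and $y$ is regular,
  \[
    V\eta=\frac12\sum_{\alpha>0}
    \frac{\alpha(\eta)}{\abs{\alpha(\tau)}}\,\alpha^\vee .
  \]
\end{lemma}

\begin{proof}
  By continuity we may assume that no two of the vectors $\alpha(\tau)$,
  $\alpha>0$, are parallel. Let $\ell$ lie over $(\tau,\tau)$; it lies in
  the open stratum. For dominant $\lambda$ we have
  $F_\lambda\ell(z)=f_\lambda(z)v_\lambda$, where $f_\lambda$ is a binary
  form of degree $\sum_{\alpha>0}\ip{\lambda,\alpha^\vee}$ and
  $f_{\lambda+\lambda'}=f_\lambda f_{\lambda'}$. It can vanish only where
  some $\alpha(\tau[z])$ does. We can factorise
  \[
    \alpha(\tau[z])=l_\alpha(z)\,\overline{l_\alpha(jz)},\qquad
    \abs{l_\alpha(1,0)}^2=\abs{\alpha(\tau)}+\alpha(\chi),
  \]
  with $l_\alpha$ linear.

  Rotate a zero of $\alpha(\tau[z])$ to $(1,0)$ for the moment, and put
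  $q=\ell(1,0)$. The cone $C(q)$ contains $\alpha^\perp$ by
  Lemma~\ref{lem:fibre}. It is not all of $\af$, because the closed orbit
  over $(y,y)$ is not in the open stratum. So it is the half-space
  containing $\chi$. It follows that, for strictly dominant $\lambda$,
  the zeros of $f_\lambda$ are exactly those of the $l_\alpha$,
  $\alpha>0$.

  By \eqref{eq:F}, the order of $f_\lambda$ at the zero of $l_\alpha$ is
  the least order of $f\circ\ell$ for $f\in R_\lambda$. It does not
  change if we add to $\lambda$ a weight $\kappa\perp\alpha$, since
  $R_\kappa$ and $R_{-\kappa}$ do not vanish at $q$, again by
  \eqref{eq:F}. Being additive in $\lambda$, it equals
  $m_\alpha\ip{\lambda,\alpha^\vee}$ for an integer
  $m_\alpha\geqslant1$. Comparing degrees gives $m_\alpha=1$, so
  \[
    f_\lambda=c_\lambda\prod_{\alpha>0}
    l_\alpha^{\ip{\lambda,\alpha^\vee}} .
  \]
  The Hermitian product $(F_\lambda,F_\lambda\circ\sigma)$ is a
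  $G\times T_\C$-invariant regular function, hence a polynomial in $\nu$.
  Its value at $\ell(1,0)$ is
  $\abs{c_\lambda}^2\prod\alpha(y)^{\ip{\lambda,\alpha^\vee}}$, so
  $\abs{c_\lambda}$ depends only on $y$. Therefore, up to a function of
  $y$,
  \[
    \psi([1,y],\chi)=\frac12\sum_{\alpha>0}
    \log\bigl(\abs{\alpha(\tau)}+\alpha(\chi)\bigr)\,\alpha^\vee ,
  \]
  and we differentiate with respect to $\chi$.
\end{proof}

\begin{theorem}
  \label{thm:potential}
  The function
  \[
    \rho=\frac23\int_0^\infty\bigl(\abs{A(t)}^2-\abs\tau^2\bigr)\,dt
    +\sum_{\alpha>0}\abs{\ip{\alpha^\vee,\tau}}
  \]
  is continuous on $Q$, positive away from the vertex, and invariant
  under $\SU(2)\times K\times(T\rtimes W)$. Each stratum other than the
  vertex is a metric cone with radius $\sqrt{2\rho}$, and for each of its
  complex structures the K\"ahler form is $i\partial\bar\partial\rho$.
\end{theorem}

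\begin{proof}
  The integrand equals $6\int_t^\infty\phi$, so by Lemma~\ref{lem:decay}
  it lies between $0$ and $\min(\abs A^2,Ct^{-2})$. This gives
  continuity. Invariance is clear, and $\rho=0$ forces $A=\tau=0$.

  Let $\Xi$ generate the dilations on a stratum $S$, and put
  $\rho_S=\frac12\abs\Xi^2$. The circle generated by $I_1\Xi$ preserves
  $\omega_1$, so $\met(\Xi,\cdot)$ is closed. As the Lie derivative of
  $\met$ along $\Xi$ is $2\met$, the covariant derivative of $\Xi$ is the
  identity. So $S$ is a cone with potential $\rho_S$, and $\Xi$ is the
  gradient of $\rho_S$. Since $a$ and $\chi$ have degree two,
  \begin{equation}
    \label{eq:drho}
    \sX_b\rho_S=2\ip{a,b},\qquad \sY_\eta\rho_S=2\ip{\chi,\eta}
    \qquad(b\in i\kf,\ \eta\in\af).
  \end{equation}
  We must show that $\rho_S=\rho$.

  Suppose first that $y$ is regular. The field $\sY_\chi-\sX_a$ is the
  gradient of $\frac12(\abs\chi^2-\abs a^2)$, which is $T_\C$-invariant
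  by \eqref{eq:conserved}. So it is orthogonal to the $\sY_\eta$,
  preserves $\tau$, and covers the Nahm flow on $\cM(\tau,0)$. By
  \eqref{eq:drho} and \eqref{eq:conserved}, $\rho_S$ decreases along it
  at the rate $\frac23(\abs A^2-\abs\tau^2)$. It remains to evaluate
  $\rho_S$ at a point with $A=\tau$. Such a point is fixed by the
  antidiagonal torus in $K\times T$, which acts without fixed vectors on
  the tangent space $\gf/\hf$ of $\cM(\tau,0)$. So $\Xi$ lies in the
  quaternionic span of the $T$-orbit, and it is orthogonal to the orbit
  itself. From $\Xi\tau=2\tau$, \eqref{eq:Vinv} and
  Lemma~\ref{lem:constant} we get
  \[
    \rho_S=2\sum_k\ip{V\tau_k,\tau_k}
    =\sum_{\alpha>0}\abs{\ip{\alpha^\vee,\tau}} .
  \]
  Thus $\rho_S=\rho$ on the open stratum.

  By continuity of $\rho$, $a$ and $\chi$, the integrated form of
  \eqref{eq:drho} holds for $\rho$ on all of $Q$. So on any stratum
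  $S=S(L,O)$ the difference $\rho-\rho_S$ is $G\times T_\C$-invariant.
  Where $Z(y)=L$ the fibres of $\nu$ in $S$ are single
  $G\times T_\C$-orbits, so there the difference is a function of
  $(\tau_2,\tau_3)$. By $\SU(2)$-invariance, on a dense open set it is a
  function of any two of $\tau_1,\tau_2,\tau_3$, and is therefore locally
  constant. Being homogeneous of degree two, it vanishes.
\end{proof}

A symplectic leaf of $Q$ may contain several strata. Continuity of $\rho$
lets us remove the apparent singularities between them, by a theorem of
Nghiem \cite[Theorem 1.5]{Nghiem}. This states that, on an affine cone
with log terminal singularities, a locally bounded plurisubharmonic
radial function which solves the Calabi--Yau equation in the sense of
Bedford and Taylor is smooth on the regular locus.

\begin{corollary}
  \label{cor:leaves}
  The restriction of $\rho$ to any symplectic leaf of $Q$, and in
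  particular to the smooth locus, is the potential of a smooth
  hyperk\"ahler metric.
\end{corollary}

\begin{proof}
  As $Q$ has symplectic singularities \cite{Gannon}, each leaf $\Lambda$
  is a smooth locally closed subvariety, and the normalisation
  $\tilde\Lambda$ of its closure has symplectic singularities
  \cite[Theorems 2.3 and 2.5]{Kaledin}. So $\tilde\Lambda$ is a cone with
  canonical Gorenstein singularities. Let $2n$ be its dimension and let
  $S$ be the stratum which is dense in $\Lambda$. The pull-back of $\rho$
  to $\tilde\Lambda$ is continuous, and is plurisubharmonic on $S$, hence
  everywhere. On $S$ the measure $(i\partial\bar\partial\rho)^{2n}$ is a
  constant multiple of $\Omega^n\wedge\bar\Omega^n$. Neither measure
  charges a proper subvariety, so the equation holds on $\tilde\Lambda$.
  By Nghiem's theorem $\rho$ is smooth on $\Lambda$. The equation then
  shows that $i\partial\bar\partial\rho$ is positive definite, and the
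  hyperk\"ahler identities extend from $S$ by continuity.
\end{proof}

\begin{remark}
  For $K=\SU(n)$, scaling all the maps in a quiver of \cite{DKS} gives
  $\mu$ degree two and the $k$th fundamental map $F_\varpi$ degree
  $k(n-k)$, so it induces our grading. The quiver potential and $\rho$
  therefore define K\"ahler--Einstein metrics with continuous potentials
  on the same log Fano quotient of $Q$ by $\C^*$. By the uniqueness
  theorem \cite[Theorem 5.1]{BBEGZ} these differ by an automorphism. In
  this sense we recover the metric of \cite{DKS}.
\end{remark}

By \eqref{eq:SP}, the stratum $S(L,O)$ has complex dimension
$\dim G-\dim L'+\dim\zf+\dim O$.

\begin{example}
  For $K=\SU(2)$ we have $Q=\C^4$, and the strata are the origin and its
  complement. By Corollary~\ref{cor:leaves} the metric is a cone which is
  smooth at its vertex, so it is flat. For $K=\SU(3)$ there are the open
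  stratum, of dimension $10$, a stratum of dimension $6$ for each of the
  three positive roots, the minimal nilpotent orbit and the vertex. The
  quiver construction of \cite[\S6]{DKS} also gives six strata.
\end{example}

\begin{example}
  For $K=G_2$ there are eleven strata. The open one has dimension $16$,
  and each of the six positive roots gives one of dimension $12$. The
  other four make up the fixed locus of $T$. They are the non-regular
  nilpotent orbits, of dimensions $10$, $8$, $6$ and $0$, and by
  Theorem~\ref{thm:main}(iii) they carry Kronheimer's metrics.
\end{example}

\end{document}
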